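# Nonarithmetic ball quotients cut out by linear equations on periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the loci given by linear equations on periods in an arbitrary algebraic family of abelian varieties with marked $1$-forms. For every $n\ge2$, the loci uniformized by the holomorphic $n$-ball provide only finitely many commensurability classes of nonarithmetic lattices. For $n=1$, the opposite was discovered by Calta and McMullen.

## 1. Introduction

Deligne–Mostow [DM] and Thurston [Thu] identified certain spaces of flat cone spheres with quotients of the holomorphic ball. The uniformizing map is formed by the periods of a $1$-form on a cyclic cover of the sphere, and a few of the resulting lattices are nonarithmetic. More examples have been found since (see, for instance, [DPP], [Yu]), but only finitely many. Anan′in, Grossi, Lee, and dos Reis turned to curved cone spheres with the following question in mind. For compact quotients and $n=2$, it is part of [AGLR, Problem 1.1]; see also [Fis, Question 3.5].

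**1.1. Problem.** Given $n\ge2$, do the nonarithmetic quotients of the $n$-ball form infinitely many commensurability classes?

**1.2. Outline.** One may hope to find infinitely many such quotients inside a single well-chosen moduli space. For $n=1$, this can be done by imposing linear equations on periods. We prove that, for $n\ge2$, it cannot be done in any algebraic family of abelian varieties. Problem 1.1 itself remains open, since the family can be varied and equations of other kinds can be imposed.

**1.2.1. Toy example.** Take the curves of genus $2$ with a $1$-form $\omega$ having a double zero. Fix a real plane in the first cohomology, and require the class of $\omega$ to lie in its complexification $\Sigma$. The resulting loci are Teichmüller discs, and $\omega$ identifies each of them with the disc of positive lines in $\Sigma$. By [Cal] and [McM], suitable planes defined over any real quadratic field give discs whose stabilizers are nonarithmetic lattices with that trace field.

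**1.2.2. General case.** Equip $V:=\mathbb C^{2g}$ with a symplectic form $(-,-)$ defined over $\mathbb Q$ and with the hermitian form $i(x,\overline y)$. Put $G:=\operatorname{Sp}V$, and let $\Lambda\subset G(\mathbb Q)$ be a neat arithmetic group. The Siegel space $\mathfrak H$ consists of the positive lagrangian subspaces $F\subset V$. We think of $F$ as the space of holomorphic $1$-forms on an abelian variety.

Let $\mathfrak F$ be the space of triples $(F,\ell,E)$, where $F\in\mathfrak H$ and the subspaces $\ell,E\subset F$ have dimensions $1$ and $n$. A *family* is any closed algebraic subvariety $M\subset\Lambda\backslash\mathfrak F$. Its preimage in $\mathfrak F$ is denoted by $\widetilde M$.

A subspace $\Sigma\subset V$ of signature $(1,n)$ imposes linear equations on the periods:
$$\mathfrak F_\Sigma:=\{(F,\ell,E)\mid\ell\subset\Sigma,\ E\subset\overline\Sigma\}.$$
Here $\Sigma=\ell\oplus\overline E$. So, $\mathfrak F_\Sigma$ can be identified with the locus in $\mathfrak H$ where $\Sigma$ is a Hodge substructure.

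A *leaf* of $M$ is an irreducible analytic component $\widetilde X$ of some $\widetilde M\cap\mathfrak F_\Sigma$. The line $\ell$ maps $\widetilde X$ to the ball $\mathrm B\Sigma$ of positive lines in $\Sigma$. We call $\widetilde X$ a *ball leaf* if this map is biholomorphic and the stabilizer $\Gamma\subset\Lambda$ of $\widetilde X$ acts on $\mathrm B\Sigma$ as a lattice. Our result (Theorem 5.1) is the following.

*For $n\ge2$, the nonarithmetic lattices of the ball leaves of any family fall into finitely many commensurability classes.*

**1.2.3. Scope of the theorem.** Nothing is assumed about compactness, trace fields, or totally geodesic curves, so both types of quotients from [AGLR] are covered. If $M$ constrains only $F$, the leaves are the loci in a subvariety of $\Lambda\backslash\mathfrak H$ where the complex variation of Hodge structure splits off $\Sigma$. If $M$ also constrains $\ell$, say by prescribing the zeros of a form on a curve, we get eigenform loci as in 1.2.1.

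The Deligne–Mostow quotients come from ball leaves of suitable families [CoW], and so does every compact quotient of the $2$-ball, by [EsG] and [LaS].

Nonarithmeticity is necessary. For $g=n+1$, the family $M=\Lambda\backslash\mathfrak F$ has ball leaves giving Picard modular groups over all imaginary quadratic fields.

**1.2.4. Plan of the proof.** We lift a sequence of nonarithmetic ball leaves to the bundle of frames of $V$ and take the Zariski closure. After fixing its rational first integrals, the leaves become generically transversal intersections of the closure with orbits of one group (Lemmas 4.3 and 4.4). The tangent space of the closure is then described by a rational tensor $\varphi$ on each quotient.

An auxiliary polynomial shows that the poles of $\varphi$ have density tending to zero (Proposition 4.5.2). For $n\ge2$, certain bundles on a ball quotient have no rational sections with so few poles (Lemma 3.2). This kills some components of $\varphi$ and produces two divergence-free vector fields on the closure. Their commutator has nonzero divergence, because a Galois conjugate of the lattice is unbounded. The contradiction is avoided only when the quotients are fibres of a single algebraic map, and then they are commensurable.

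**1.3. Related works.** Eskin, Filip, and Wright [EFW] proved finiteness theorems for orbit closures of translation surfaces and isolated the rank $2$ situation of 1.2.1 as the exception. Baldi and Ullmo [BUl] realized ball quotients in integral period domains. They, and independently Bader, Fisher, Miller, and Stover [BFMS], proved that a *fixed* nonarithmetic quotient has finitely many maximal totally geodesic subvarieties.

The geometric Zilber–Pink theorems of [BKU] and [BUr] control atypical intersections in general. Our Lemma 4.3 is a reduction of this kind, in the differential spirit of [BCFN]. Those theorems do not bound *typical* intersections, such as the discs in 1.2.1, and the typical case is the subject of the rest of our proof.

The degrees in Lemma 3.1 are related to the Lyapunov exponents of Kappes and Möller [KaM]. Section 3 combines Kodaira–Saito vanishing with Bogomolov's covering trick. Proposition 4.5.2 uses Siegel's method, applied to formal subvarieties as in [Bos].

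## 2. Preliminary remarks

From now on, $n\ge2$ and Lie algebras are complex. A point $F\in\mathfrak H$ defines $z\in\mathfrak g$ acting as $\frac12$ on $F$ and as $-\frac12$ on $\overline F$. This grades $\mathfrak g=\mathfrak g^{-1}\oplus\mathfrak g^0\oplus\mathfrak g^1$ and every subspace normalized by $z$.

**2.1. Remark** [De1], [De2], [And]. *Let a smooth connected variety be mapped algebraically to $\Lambda\backslash\mathfrak H$. Let $F$ be a point of a lift of this map, and let $H$ be the identity component of the Zariski closure of the monodromy. Then $H$ is a semisimple $\mathbb Q$-group without compact $\mathbb Q$-factors, $z$ normalizes $\mathfrak h$, and the lift lies in $H(\mathbb R)F$. Every simple ideal of $\mathfrak h$ is defined over $\mathbb R$, and it is compact iff it commutes with $z$. Flat tensors and flat subbundles are algebraic.*

In the rest of this section and in Section 3, $\widetilde X$ is a ball leaf with a nonarithmetic lattice $\Gamma$. Passing to a subgroup of finite index, we assume that $\Gamma$ lies in $H$ and lifts to a neat subgroup of the simply connected cover of $H$. We also assume that $X:=\Gamma\backslash\widetilde X$ has a smooth projective toroidal compactification $\overline X$, whose boundary is a possibly empty disjoint union of abelian varieties [Mok], [BUl, Section 3].

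Every irreducible $\mathfrak h$-module now underlies a polarized complex variation of Hodge structure on $X$ with unipotent local monodromy. We extend its Hodge bundles canonically to $\overline X$. If a variation $U$ has two Hodge levels, $U^+$ denotes its Hodge subbundle and $U^-:=U/U^+$.

Put $L:=\Sigma^+$ and $W:=\Sigma^-$. The logarithmic tangent and cotangent bundles are
$$T=W\otimes L^{-1},\qquad\Omega=W^*\otimes L,\qquad\text{and}\quad\det W=L^{-1}.$$
A multiple of $L$ embeds $X$ and contracts the boundary components to points [Mok].

We put $\deg D:=D\cdot L^{n-1}/L^n$. Let $C\subset X$ be a general complete intersection of $n-1$ divisors from a large multiple of $L$. We normalize degrees on $C$ by $\deg L=1$ and denote by $\mu(\mathcal E)$ the maximal slope of a subbundle of $\mathcal E|_C$. This number is additive in tensor products and is unchanged by finite covers of $C$. The bundle $T|_C$ is semistable, by [Gue] and the restriction theorem of Mehta–Ramanathan and Flenner.

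**2.2. Remark.** *If $U$ has two Hodge levels, then $U^+$, $(U^-)^*$, and $L\otimes(U^+)^*$ are nef. On a boundary component, $U^\pm$ are numerically flat.*

**Proof.** On a boundary component, the Hodge bundles are successive extensions of Hodge bundles of polarized variations on an abelian variety, and these are flat. For other curves we use the Hodge metrics, whose singularities do not contribute to degrees. The first two bundles are semipositive by Griffiths' curvature formula. So is the third: by the Schwarz–Pick lemma, the operator norm of the Higgs field $\theta(v):U^+\to U^-$ is at most the norm of $v\in\operatorname{Hom}(L,W)$. $\blacksquare$

By Borel density, one simple ideal $\mathfrak h_1\subset\mathfrak h$ acts on $\Sigma$ as $\mathfrak{sl}\,\Sigma$, and the others act trivially.

**2.3. Remark.** *Some Galois conjugate $\mathfrak h'\ne\mathfrak h_1$ of $\mathfrak h_1$ is noncompact.*

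**Proof.** Otherwise, the integral points of the $\mathbb Q$-simple factor containing $\mathfrak h_1$ would act on $\mathrm B\Sigma$ as an arithmetic lattice virtually containing $\Gamma$. $\blacksquare$

We fix such an $\mathfrak h'\simeq\mathfrak{sl}_{n+1}$. Its standard module $\Sigma'$ has two Hodge levels. Dualizing if necessary, we assume $\operatorname{rk}\Sigma'^+\le\operatorname{rk}\Sigma'^-$.

An irreducible $\mathfrak h$-module is *short* if it has two Hodge levels and $\mathfrak h'$ acts on it nontrivially. The lengths of Hodge filtrations add in tensor products, so the other noncompact ideals act trivially on a short module. Therefore, a short module is the tensor product of some $\bigwedge^k\Sigma'$ with a unitary flat bundle. Here $k\in\{1,n\}$ unless $\Sigma'^+$ is a line.

**2.4. Remark.** *Let $Y$ be a smooth projective variety with a simple normal crossing boundary.*

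**a.** *Let $(\mathcal E,\theta)$ be the Higgs bundle of a polarized complex variation with unipotent local monodromy, and let $A$ be an ample line bundle. Then the complex $\mathcal E\otimes\Omega_Y^\bullet(\log)\otimes A^{-1}$ with differential $\theta$ has no hypercohomology in degrees less than $\dim Y$.*

**b.** *If $D$ is a big divisor, there are a generically finite cover $\pi:Y'\to Y$, where $Y'$ is smooth with a simple normal crossing boundary, and an ample line bundle $A\subset\pi^*\mathcal O(D)$. The number $A^{\dim Y}/\deg\pi$ can be made arbitrarily close to the volume of $D$.*

Part **a** is the Serre dual of [Ara, Theorem 3]. Part **b** is Fujita approximation followed by a Kawamata covering [Laz, 11.4.4, 4.1.12].

## 3. Technical lemmas

Put $c:=\frac1{n(n+1)}$.

**3.1. Lemma.** *If $U$ is short, then $\mu(U^+)\le1-c$.*

**Proof.** Suppose first that $U$ is $\Sigma'$ or its dual and that $\theta:U^+\otimes T\to U^-$ has generic rank at most $n-1$. Take a semistable subbundle $N\subset U^+|_C$ of maximal slope $\mu$, and let $I:=\theta(N\otimes T)$ have rank $r$. Since $N\otimes T$ is semistable,
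$$\deg I\ge r\Big(\mu-\frac{n+1}n\Big).$$
Since $N\oplus I$ is a Higgs subsheaf, $\deg N+\deg I\le0$. Hence,
$$\mu\le\frac r{r+1}\cdot\frac{n+1}n\le1-\frac1{n^2}.$$
This settles the case where both Hodge numbers of $\Sigma'$ exceed $1$.

Now let $L':=\Sigma'^+$ be a line. As $(\bigwedge^k\Sigma')^+=L'\otimes\bigwedge^{k-1}\Sigma'^-$, it suffices to bound $\deg L'$. By the above, we can assume that the period map of $\Sigma'$ is generically étale. Its logarithmic jacobian divisor is $J\sim(n+1)(L-L')$, which is nef by Remark 2.2.

Take commuting logarithmic coordinate fields and a local generator $u$ of $L'$. By Cramer's rule,
$$\nabla_a\nabla_bu=\sum_k\gamma'^k_{ab}\nabla_ku+\gamma'_{ab}u,$$
where the poles of the coefficients are bounded by $J$. A generator of $L$ gives analogous coefficients $\gamma^k_{ab}$ without poles. The trace-free part of $\gamma'^k_{ab}-\gamma^k_{ab}$ is the Schwarzian tensor
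$$s\in H^0\big((S^2\Omega\otimes T)_0(J)\big).$$
If $s=0$, the two period maps would differ by a projective transformation, and the two projective representations of $\Gamma$ would be conjugate. This is impossible because $\mathfrak h'\ne\mathfrak h_1$.

The top Hodge bundle of $S^2\Sigma^*$ is $S^2W^*$. So, its Higgs complex has the direct summand
$$S^2W^*\otimes\Omega^{n-1}\longrightarrow W^*\otimes L^{-1}\otimes\Omega^n,$$
placed in degrees $n-1$ and $n$. The first term equals $S^2\Omega\otimes T\otimes L^{n-1}$, and the map is the contraction. Thus, $s$ is a nonzero class of degree $n-1$ in this complex twisted by the inverse of $(n-1)L-J$. The class stays nonzero on generically finite covers. By Remark 2.4, $(n-1)L-J$ is not big.

Siu's criterion [Laz, 2.2.15] now gives $n-1\le n\deg J$, that is,
$$\deg L'\le1-\frac{n-1}{n(n+1)}\le1-c.\qquad\blacksquare$$

**3.2. Lemma.** *Let $N:=U_1^-\otimes\dots\otimes U_r^-$, where $r\ge1$ and the $U_j$ are short. Let $s:W\dashrightarrow N$ be a rational homomorphism. Suppose that its polar divisor in $X$ has multiplicities at most $e$ and degree less than $\frac c{2e+2}$. Then $s=0$.*

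**Proof.** Suppose that $s\ne0$, and let $R$ be its exact polar divisor on $\overline X$. Let $Y\subset\overline X$ be a general complete intersection of $n-2$ divisors from our multiple of $L$. For $n=2$, we have $Y=\overline X$. For $n>2$, the surface $Y$ misses the boundary. All intersection numbers below are taken on $Y$.

Let $D$ be a component of $R$. If $D$ is not in the boundary, the nef bundle $T\otimes L^2=\bigwedge^{n-1}W^*$ maps generically onto $\mathcal O_D(D+2L)$. Hence, $D^2\ge-2L\cdot D$, and so $R\cdot D\ge-2eL\cdot D$.

If $D$ is a boundary curve, $s$ restricts to a nonzero section of $(W^*\otimes N)(R)|_D$. Then $R\cdot D\ge0$ by numerical flatness.

Summing over the components, we get $R^2\ge-2eL\cdot R$. Consequently,
$$(L-R)^2>(1-c)L^2,\qquad(L-R)\cdot L>0.$$
By Riemann–Roch, $L-R$ is big on $Y$ with volume exceeding $(1-c)L^2$. Choose $Y'\to Y$ and an ample $A\subset\mathcal O_{Y'}(L-R)$ as in Remark 2.4 **b**, with $A^2>(1-c)L^2$ on $Y'$. The Hodge index theorem gives
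$$A\cdot L>(1-c)L^2.\tag{3.3}$$

Since $W^*=\Omega\otimes L^{-1}$, we can view $s$ as a section of $\Omega\otimes N\otimes\mathcal O(R-L)$. As $Y$ is general, $s$ pulls back to a nonzero section of $\Omega^1_{Y'}(\log)\otimes N\otimes A^{-1}$.

The bundle $N$ is the lowest Hodge bundle of $U_1\otimes\dots\otimes U_r$. Denote the next one by $N_1$. The Higgs complex has the direct summand $N_1\to N\otimes\Omega^1_{Y'}(\log)$ in degrees $0$ and $1$. By Remark 2.4 **a**, our section comes from a nonzero homomorphism $A\to N_1$.

Each summand of $N_1$ has one factor $U_j^+$, and its other factors are of the form $U_k^-$. By Lemma 3.1 and Remark 2.2, $\mu(N_1)\le1-c$. Restricting $A\to N_1$ to the preimage of a general $C\subset Y$, we contradict (3.3). $\blacksquare$

## 4. The space of frames

In this section, we fix a family $M$ and an infinite sequence $\widetilde X_i$ of its nonarithmetic ball leaves. The objects of Section 2 acquire the index $i$. We freely discard finitely many terms.

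**4.1. Frames.** Choose a point in each leaf. The tuples $(z,\mathfrak h,\mathfrak h_1,\mathfrak h',\Sigma,\overline\Sigma)$ so obtained fall into finitely many $G$-conjugacy classes. Indeed, $\mathfrak g$ has finitely many conjugacy classes of semisimple subalgebras. The normalizer of each is reductive, so it has finitely many classes of semisimple elements with eigenvalues $\pm\frac12$. Finally, $z$ acts trivially on the multiplicity space of $\Sigma$ in $V$, since $\Sigma$ already has both Hodge levels. As $\overline\Sigma\simeq\Sigma^*\not\simeq\Sigma$, the centralizer of $\mathfrak h$ and $z$ contains the general linear group of this space. It is therefore transitive on the nondegenerately paired copies of $\Sigma$ and $\overline\Sigma$.

Passing to a subsequence, we assume that the $i$th tuple is the image of a fixed one under some $p_i\in G$. We write the fixed tuple without indices. Let $F_0$ be its Hodge subspace, $Q\subset G$ the stabilizer of $F_0$, and $Q_H:=Q\cap H$. Put
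$$P:=\Lambda\backslash\{p\in G\mid pF_0\in\mathfrak H\},\qquad P_i:=\Gamma_i\backslash\{p\in p_iH\mid pF_0\in\widetilde X_i\}.$$

The space $P$ is the algebraic $Q$-bundle of frames of de Rham cohomology adapted to the Hodge filtration. It is quasi-affine because the Hodge line bundle is ample. The left-invariant fields $\xi\in\mathfrak g$ are algebraic, since the Gauss–Manin connection is, and they identify every tangent space of $P$ with $\mathfrak g$.

The space $P_i$ is a principal $Q_H$-bundle over $X_i$, algebraically immersed in $P$. The algebraic map
$$p\mapsto\big(pF_0,\ p(\Sigma\cap F_0),\ p(\overline\Sigma\cap F_0)\big)$$
sends every $P_i$ into $M$.

Write $\mathfrak h=\mathfrak h_1\oplus\mathfrak h_2$ and $\mathfrak n:=\mathfrak h_2^{-1}$. Since $\widetilde X_i\to\mathrm B\Sigma_i$ is biholomorphic, at *every* point of $P_i$ we have
$$\mathfrak h=TP_i\oplus\mathfrak n.$$

**4.2. The closure.** Take a minimal Zariski closed subset $Z\subset P$ containing infinitely many $P_i$, and keep only those $P_i$. Then $Z$ is irreducible, is $Q_H$-invariant, and maps into $M$. Each proper closed subset of $Z$ contains only finitely many $P_i$.

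The rational functions on $Z$ that are constant on almost every $P_i$ form a field $K$, which is algebraically closed in $\mathbb C(Z)$. It defines a $Q_H$-invariant rational map to a smooth affine variety $B$, with irreducible general fibres. We replace $Z$ by the closure of the graph in $P\times B$. Then $P_i$ lies over a point $b_i\in B$.

Choose a dense open $Q_H$-invariant subset $Z^\circ\subset Z$ that is smooth over $B$ and is a locally trivial topological fibration over its image, with connected fibres. Let $Z_i$ be its fibre over $b_i$. At a point of $Z^\circ$, let $\mathfrak t\subset\mathfrak g$ be the tangent space to the fibre, and put
$$\mathfrak u:=\mathfrak t+\mathfrak h.$$
We can assume that $\dim\mathfrak u$ is constant.

A constructible condition that holds on a Zariski dense subset of almost every $P_i$ holds on a dense open subset of $Z$. Whenever this occurs, we shrink $Z^\circ$ accordingly. This does not change the monodromy of general fibres.

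**4.3. Lemma.** *The subspace $\mathfrak u$ is constant on $Z_i$, and $\operatorname{Ad}(p_i)\mathfrak u$ is the Lie algebra of the algebraic monodromy group of $Z_i$. In particular, $\mathfrak u$ is semisimple and graded by $z$.*

**Proof.** Lift $Z_i$ to $G$ and project it to $G/H$. This map has constant rank and contracts the lift of $P_i\cap Z^\circ$, which is connected. So, the image of its differential is constant along this lift. In other words, $\operatorname{Ad}(p)\mathfrak u$ is constant there.

This constant subspace is invariant under $\Gamma_i$, hence under $H_i=p_iHp_i^{-1}$. It follows that $\mathfrak u$ itself is $H$-invariant and constant on $P_i\cap Z^\circ$. By the definition of $K$, it is constant on $Z_i$.

Locally, the saturation of the lift of $Z_i$ by right translations from $H$ is a manifold whose tangent space is everywhere $\mathfrak u$. Hence, $\mathfrak u$ is a subalgebra, and a connected lift of $Z_i$ lies in one coset of the corresponding analytic subgroup. That subgroup contains the derived group of its Zariski closure. The monodromy algebra $\mathfrak k$ of $Z_i$ is semisimple, so
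$$\operatorname{Ad}(p^{-1})\mathfrak k\subset\mathfrak u.$$

Conversely, the monodromy algebras of the fibres form a flat, hence algebraic, subbundle over $Z^\circ$. Consider the distribution $\mathfrak t\cap\operatorname{Ad}(p^{-1})\mathfrak k$. On a finite cover of a fibre, its leaves are level sets of the coordinates, in the frame $p$, of the flat tensors. Thus, it is a foliation with algebraic leaves, and so it is given by rational first integrals [Gom].

Each $P_i$ is tangent to this foliation because $\mathfrak k$ contains $\operatorname{Ad}(p_i)\mathfrak h$. So, the first integrals belong to $K$, and $\mathfrak t\subset\operatorname{Ad}(p^{-1})\mathfrak k$. This gives the opposite inclusion along $P_i$. $\blacksquare$

Let $\mathfrak r\supset\mathfrak h$ be the stabilizer of $\Sigma$ and $\overline\Sigma$ in $\mathfrak g$. Let $\mathfrak s\subset\mathfrak q$ be the stabilizer of $F_0$, $\Sigma\cap F_0$, and $\overline\Sigma\cap F_0$.

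**4.4. Lemma.** *On $Z^\circ$, we have*
$$\mathfrak u=\mathfrak t\oplus\mathfrak n,\qquad\mathfrak u\cap\mathfrak s\subset\mathfrak t,\qquad\mathfrak u\cap\mathfrak r\subset\mathfrak h+\mathfrak q.$$

**Proof.** Take $p\in P_i\cap Z^\circ$ over a point of $\widetilde X_i$ lying on no other component of $\widetilde M\cap\mathfrak F_{\Sigma_i}$. Near $(p,0)$, consider the map
$$Z_i\times(\mathfrak u\cap\mathfrak s)\to p\exp\mathfrak u,\qquad(p',\eta)\mapsto p'\exp\eta.$$
Its values are frames whose triples lie in $\widetilde M$.

Since $\mathfrak t+\mathfrak h=\mathfrak u$, this map is transversal to $p\exp(\mathfrak u\cap\mathfrak r)$. The preimage of the latter is therefore a manifold. Its points give triples in $\widetilde M\cap\mathfrak F_{\Sigma_i}$, hence in $\widetilde X_i$. Passing to tangent spaces, we get
$$\big(\mathfrak t+(\mathfrak u\cap\mathfrak s)\big)\cap\mathfrak r\subset TP_i+\mathfrak q.$$
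Intersecting with $\mathfrak h$ gives
$$\big(\mathfrak t+(\mathfrak u\cap\mathfrak s)\big)\cap\mathfrak h=TP_i\subset\mathfrak t.$$
Together with $\mathfrak u=\mathfrak t+\mathfrak h$, the second formula implies the first two claims at $p$, and the first formula implies the third. Such points $p$ are dense in $P_i$, so the claims extend to $Z^\circ$ by 4.2. $\blacksquare$

**4.5. Poles of the tangent tensor.** Let $\varphi:\mathfrak u\to\mathfrak n$ be the projection along $\mathfrak t$. If we identify $\mathfrak n$ with $\mathfrak h_2/(\mathfrak h_2\cap\mathfrak q)$, then $\varphi$ is $Q_H$-equivariant. So, it defines a rational homomorphism between the associated bundles on $X_i$. Denote its polar divisor in $X_i$ by $R_i$. The restriction $\varphi|_{\mathfrak h}$ is the projection along $TP_i$ and has no poles.

Embed $P$ and $B$ as locally closed subsets of affine spaces, with the coordinates on $P$ spanning a $Q$-invariant space of functions.

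**4.5.1. Lemma.** *There is a constant $c_1$, independent of $i$, with the following property. If a polynomial of degree at most $k$ is not identically zero on $P_i$ and vanishes on the preimage of an effective divisor $D\subset X_i$, then $\deg D\le c_1k$.*

**Proof.** The $Q_H$-translates of the polynomial span a module. Evaluating them gives a nonzero section, vanishing on $D$, of the bundle associated with the dual module. The composition factors of this bundle are direct summands of $F^{\otimes a}\otimes(F^*)^{\otimes b}$, where $F$ is the Hodge bundle and $a\le c_1k$, with $c_1$ depending only on the coordinates. Their maximal slopes are at most $a$ by Remark 2.2. $\blacksquare$

**4.5.2. Proposition.** *The multiplicities of the $R_i$ are bounded, and $\deg R_i\to0$.*

**Proof.** Choose a tuple $\Phi$ of $\dim\mathfrak n$ regular functions on $P\times B$ vanishing on $Z$ such that $\Delta:=\det(d\Phi|_{\mathfrak n})$ is not identically zero on $Z$. Then
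$$\varphi=(d\Phi|_{\mathfrak n})^{-1}d\Phi|_{\mathfrak u},$$
so the poles of $\varphi$ on $P_i$ are bounded by the zeros of $\Delta$.

Fix $0\ne v\in\mathfrak h_1^{-1}$. An *arc* is a holomorphic germ
$$t\mapsto\big(p\exp(tv+y(t)),\,b\big)\in Z,\qquad y(t)\in\mathfrak n,\quad y(0)=0,$$
on which $\Delta$ vanishes to a finite positive order. Let $D$ be a component of $R_i$. Since $\widetilde X_i$ is a graph over the ball, each general point of the preimage of $D$ is the origin of a unique arc lying in $P_i$. This arc is transversal to that preimage.

*The orders of the arcs are bounded.* By [BaM, Theorem 1.2], $P$ is covered by finitely many open sets whose lifts to $G$ are definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. Consider the equations $\Phi=0$, $\Delta=w$ at the point $\big(p\exp(tv+y),b\big)$ of such a set, with unknowns $(t,y)$. By o-minimality, the number of isolated solutions is bounded independently of $p,b,w$. An arc of order $e'$ gives $e'$ isolated solutions for small $w\ne0$. This proves the first claim.

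*The arcs form finitely many algebraic families.* By Tougeron's implicit function theorem [Tou, III.3], an arc of order $e'$ is determined by its origin and its $2e'$-jet. Its Taylor coefficients are regular functions of these data, and the series converge locally uniformly. The admissible data form a locally closed set.

Only finitely many arcs have a given origin, since each is an irreducible component of the germ $\Phi=0$ in the $(t,y)$-space. As $\Delta$ vanishes at the origins, the space of arcs has dimension at most $d-1$, where $d:=\dim Z$.

We divide this space into finitely many smooth irreducible strata $S$. On each of them, the order is constant and the locally defined map $\kappa:S\to G/H\times B$, given by $(pH,b)$, has constant rank. For each component $D$ of $R_i$, the general arcs constructed above belong to a single stratum.

*Such a stratum has dimension at most $d-2$.* Suppose that $\dim S=d-1$. Then, near any of its points, the arcs of $S$ sweep out an open subset of $Z$. The map $(p,b)\mapsto(pH,b)$ is constant along arcs, so $\kappa$ has the same rank as this map has on $Z^\circ$.

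Take one of our general arcs in $P_i$; it lies in $Z^\circ$ for small $t\ne0$. The tangent vectors to $S$ annihilated by the projection to $B$ give holomorphic vector fields along this arc, with values in $\mathfrak t$ for $t\ne0$. By the equality of ranks, they span $\mathfrak u/\mathfrak h$ for $t\ne0$. Their images in the tangent space of $G/H$ do not depend on $t$, so they also span $\mathfrak u/\mathfrak h$ at $t=0$.

Now $\varphi$ kills these fields and is holomorphic on $\mathfrak h$. Thus, it has no pole along the arc, contrary to the choice of $D$.

*The auxiliary polynomial.* Fix a stratum $S$ of dimension at most $d-2$ and a smooth projective compactification of $S$ whose boundary is a divisor. Each boundary component defines a valuation of $\mathbb C(S)$. Over the corresponding complete field, the local flows of algebraic vector fields converge, and so does the generic arc, again by Tougeron's theorem. Therefore, the $j$th Taylor coefficients of its coordinates have poles of order $O(j+1)$ along the boundary.

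It follows that the $j$th coefficient of any polynomial of degree at most $k$ along the arcs lies in a fixed space of dimension $O\big((k+j)^{d-2}\big)$.

Fix an integer $a$. Vanishing to order $ak$ on all arcs of $S$ imposes $O_a(k^{d-1})$ linear conditions. The polynomials of degree at most $k$ restrict to a space of functions on $Z$ of dimension at least $k^d/d!$. For large $k$, we thus get a polynomial that is nonzero on $Z$ and satisfies these conditions.

This polynomial is nonzero on almost every $P_i$. It vanishes to order at least $ak$ over each component of $R_i$ attached to $S$. By Lemma 4.5.1, the total degree of these components is at most $c_1/a$. As $a$ is arbitrary, the strata are finite in number, and the multiplicities are bounded, $\deg R_i\to0$. $\blacksquare$

## 5. Finiteness of nonarithmetic ball leaves

**5.1. Theorem.** *Let $n\ge2$, and let $M\subset\Lambda\backslash\mathfrak F$ be a closed algebraic subvariety. Then the nonarithmetic lattices in $\operatorname{PU}(1,n)$ provided by the ball leaves of $M$ fall into finitely many commensurability classes.*

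We keep the settings of Section 4.

**5.2. Lemma.** *For almost every $i$, the algebra $\mathfrak h'$ is an ideal of $\mathfrak u$.*

**Proof.** Let $V_1$ and $\overline V_1$ be the $\mathfrak h_1$-isotypic components of $V$ of types $\Sigma$ and $\overline\Sigma$. Put $V':=\mathfrak h'V$. Then $V'$ is a sum of short modules, and $\mathfrak h_1$ acts on it trivially. Identifying $\mathfrak g=S^2V$, put
$$\mathfrak m:=\mathfrak u\cap(V_1\otimes V'),\qquad\overline{\mathfrak m}:=\mathfrak u\cap(\overline V_1\otimes V').$$
These spaces are dual with respect to the Killing form $\langle-,-\rangle$ of $\mathfrak u$. They commute with the noncompact simple ideals of $\mathfrak h$ other than $\mathfrak h_1$ and $\mathfrak h'$.

We claim that
$$\mathfrak u=\mathfrak h'\oplus\mathfrak c\oplus\mathfrak m\oplus\overline{\mathfrak m},\tag{5.3}$$
where $\mathfrak c$ is the centralizer of $\mathfrak h'$ in $\mathfrak u$.

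Indeed, let $\mathfrak e\subset\mathfrak h^\perp$ be the sum of the remaining isotypic components for $\mathfrak h_1\oplus\mathfrak h'$. On each of them, $\mathfrak h'$ acts nontrivially, and the $\mathfrak h_1$-type is neither $\Sigma$ nor $\overline\Sigma$. Thus, $\mathfrak e\Sigma$ lies in $V'$ and has no $\mathfrak h_1$-invariants, so it is zero. Similarly, $\mathfrak e\overline\Sigma=0$. Hence, $\mathfrak e\subset\mathfrak r$, and $\mathfrak e^{-1}=0$ by Lemma 4.4. Being self-dual, $\mathfrak e$ lies in degree $0$. Then $\mathfrak h'^{\pm1}$ act on it trivially, so $\mathfrak e=0$. This proves (5.3).

Suppose that $\mathfrak m\ne0$. Write $\mathfrak m=\Sigma\otimes U$, where $U$ is a sum of short modules. Let $\mathfrak b\subset\overline{\mathfrak m}$ be the annihilator of $\Sigma^+\otimes U$.

Both $\Sigma^+\otimes U$ and $\mathfrak b$ consist of sums of products $xy$ with $x\in(V_1+\overline V_1)\cap F_0$ and $y\in V'$. Such a product acts by $w\mapsto(x,w)y+(y,w)x$. It preserves $F_0$ and kills $\Sigma\cap F_0$ and $\overline\Sigma\cap F_0$. By Lemma 4.4,
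$$\Sigma^+\otimes U\subset\mathfrak t,\qquad\mathfrak b\subset\mathfrak t.\tag{5.4}$$

*Vanishing.* Let $\varphi'$ be the component of $\varphi$ in $\mathfrak n':=\mathfrak h'^{-1}$. As a bundle, $\mathfrak n'=(\Sigma'^*)^-\otimes\Sigma'^-$. By (5.4), the restriction of $\varphi'$ to $\mathfrak a:=\Sigma\otimes U^+$ defines a rational homomorphism
$$W\dashrightarrow(U^*)^-\otimes\mathfrak n'$$
on $X_i$, with poles bounded by $R_i$. By Proposition 4.5.2 and Lemma 3.2, it vanishes for almost every $i$.

For $\xi\in\mathfrak u$, put
$$\delta(\xi):=\operatorname{tr}\big(\varphi\circ\operatorname{ad}\xi:\mathfrak n\to\mathfrak n\big).$$
For $\xi\in\mathfrak m+\overline{\mathfrak m}$, only the block $\mathfrak n'\to\mathfrak n'$ contributes. The spaces in (5.4) are $\mathfrak h'$-invariant, so $\delta$ vanishes on them.

If $\xi\in\mathfrak a$, then $[\xi,\mathfrak h'\cap\mathfrak q]\subset\mathfrak a$ is killed by $\varphi'$. Hence, $\varphi'\circ\operatorname{ad}\xi$ is a well-defined endomorphism of $\mathfrak h'/(\mathfrak h'\cap\mathfrak q)$, and $\delta|_{\mathfrak a}$ is $Q_H$-equivariant. It defines a rational homomorphism $W\dashrightarrow(U^*)^-$ with poles bounded by $R_i$. By Lemma 3.2 again, it is zero.

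These are constructible conditions. By 4.2, on the whole of $Z_i$ we have
$$\varphi'(\mathfrak a)=0,\qquad\delta(\mathfrak a)=\delta(\mathfrak b)=0.\tag{5.5}$$

*Divergence.* Every $\xi\in\mathfrak u$ gives a vector field $\widehat\xi:=\xi-\varphi(\xi)$ on $Z_i$. The isomorphism $\mathfrak t\simeq\mathfrak u/\mathfrak n$ trivializes the tangent bundle of $Z_i$ and provides a holomorphic volume form. The fields $\widehat\xi$ are constant in this trivialization. By the Maurer–Cartan equation, the commutator of two of them equals, modulo $\mathfrak n$, their pointwise bracket in $\mathfrak u$.

Therefore, $\operatorname{div}\widehat\xi$ is minus the trace of the $\mathfrak t$-block of $\operatorname{ad}\widehat\xi$ on $\mathfrak u=\mathfrak t\oplus\mathfrak n$. The full trace is zero since $\mathfrak u$ is semisimple, and $\mathfrak n$ is abelian. We obtain
$$\operatorname{div}\widehat\xi=\delta(\xi).$$

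Let $\xi\in\mathfrak a$, $\eta\in\mathfrak b$, and $\zeta:=[\xi,\eta]$. By (5.4), $\widehat\eta=\eta$. By (5.5), $\varphi(\xi)$ lies in noncompact ideals other than $\mathfrak h_1$ and $\mathfrak h'$, so it commutes with $\eta$. Hence, $[\widehat\xi,\widehat\eta]=\widehat\zeta$. Both $\widehat\xi$ and $\widehat\eta$ are divergence-free by (5.5), so
$$\delta(\zeta)=0.\tag{5.6}$$

Let $z'\in\mathfrak h'$ be the element that induces the grading of $\mathfrak h'$. On a short module it has two eigenvalues and trace zero, so both eigenvalues are nonzero. Choose $\xi\in\mathfrak a$ outside $\Sigma^+\otimes U$ with $[z',\xi]=\lambda\xi$, where $\lambda\ne0$. Choose $\eta\in\mathfrak b$ with $[z',\eta]=-\lambda\eta$ and $\langle\xi,\eta\rangle\ne0$.

Then $\zeta$ commutes with $z'$, so $\zeta\in\mathfrak h'^0\oplus\mathfrak c$ by (5.3). It also commutes with the noncompact ideals of $\mathfrak h_2$ other than $\mathfrak h'$. Consequently, $\operatorname{ad}\zeta$ preserves $\mathfrak n$, and
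$$\delta(\zeta)=\operatorname{tr}\big(\operatorname{ad}\zeta|_{\mathfrak h'^{-1}}\big)=-\tfrac12\operatorname{tr}\big(\operatorname{ad}z'\operatorname{ad}\zeta|_{\mathfrak h'}\big).$$
Invariant forms on the simple algebra $\mathfrak h'$ are proportional, so this is a nonzero multiple of
$$\langle z',\zeta\rangle=\langle[z',\xi],\eta\rangle=\lambda\langle\xi,\eta\rangle\ne0.$$
This contradicts (5.6). Thus, $\mathfrak m=\overline{\mathfrak m}=0$, and the lemma follows from (5.3). $\blacksquare$

**Proof of Theorem 5.1.** Suppose that $M$ has an infinite sequence of ball leaves with pairwise incommensurable nonarithmetic lattices, and apply Section 4 to it.

The algebras $\operatorname{Ad}(p_i)\mathfrak h\subset\operatorname{Ad}(p_i)\mathfrak u$ are defined over $\mathbb Q$, and the ideals corresponding to $\mathfrak h_1$ and $\mathfrak h'$ are Galois conjugate. So, by Lemma 5.2, $\mathfrak h_1$ is an ideal of $\mathfrak u$ as well.

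The complementary ideal acts on $V_1$ and $\overline V_1$ through their multiplicity spaces, each of which has a single Hodge level. Its part of degree $-1$ therefore kills $\Sigma$ and $\overline\Sigma$. By Lemma 4.4, $\mathfrak u^{-1}=\mathfrak h^{-1}$, and by duality, $\mathfrak u^1=\mathfrak h^1$.

Thus, $\mathfrak h$ contains every noncompact simple ideal of $\mathfrak u$. By Remark 2.1, every simple ideal of the monodromy algebra is Galois conjugate to a noncompact one. Hence, $\mathfrak u=\mathfrak h$.

Now $\dim Z_i=\dim\mathfrak h-\dim\mathfrak n=\dim P_i$, so $P_i$ dominates $Z_i$. It follows that $\Gamma_i$ has finite index in the monodromy group of $Z_i$. These monodromy groups are all conjugate in $\Lambda$, since the $Z_i$ are fibres of one locally trivial fibration over a connected base. The $\Gamma_i$ are therefore abstractly commensurable. By Mostow–Prasad rigidity, they are commensurable up to isometries of the ball, a contradiction. $\blacksquare$
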